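\documentclass[12pt,amsthm,seceqn]{elsart}

\usepackage{amssymb,amsmath}

\newcommand{\vp}{\varepsilon}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{mythm}[lemma]{Theorem}
\newtheorem{mycor}[lemma]{Corollary}

\theoremstyle{remark}
\newtheorem{myrem}[lemma]{Remark}

\begin{document}

\begin{frontmatter}

\title{Invariant Subalgebras and Entropy of Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the hyperfinite ${\rm II}_1$ factor, and let $\alpha$ be an
automorphism of $M$ with positive Connes--St{\o}rmer entropy. Sinai's theorem
shows that the entropy of an ergodic transformation is carried by its Bernoulli
factors, and A.~Skalski has asked whether the entropy of $\alpha$ must at least
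be carried by invariant abelian subalgebras. We show that it need not be. For
each prime $p\ge 5$ we construct a mixing automorphism of entropy $\log p$ and
find all of its invariant von Neumann subalgebras. Apart from the scalars, each
is a subfactor of finite index and each has entropy $\log p$. No commutativity
is gained by passing to a power, to a tensor product with an arbitrary second
system, or to the crossed product. In particular, there is an inner automorphism
of positive entropy which acts trivially on every invariant abelian subalgebra.
The construction also gives an automorphism of an AF algebra whose topological
entropy is $\log p$ on every non--trivial invariant $C^*$--subalgebra.
\end{abstract}

\end{frontmatter}

\section{Introduction}\label{sec1}

\indent

In \cite{CS}, Connes and St{\o}rmer extended the Kolmogorov--Sinai invariant to
an entropy $H(\alpha)$ for trace preserving automorphisms of finite von Neumann
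algebras. The theory was carried over to states on $C^*$--algebras in
\cite{CNT}, and a topological entropy $ht(\alpha)$ was supplied by Voiculescu,
\cite{V}, and Brown, \cite{Br}. A good deal is known about the constructions
which preserve these invariants. For example, St{\o}rmer's question about
crossed products was answered in \cite{Br} for discrete abelian groups, and by
Pop and Smith, \cite{PS}, for a class of locally compact groups which includes
the compact ones. Much less is known about where the entropy of an automorphism
comes from. In ergodic theory this is explained by Sinai's theorem, \cite{Si}:
an ergodic transformation of entropy $h$ has a Bernoulli factor of each entropy
in $(0,h]$. Austin, \cite{Au}, has shown that all but an arbitrarily small part
of the entropy even splits off as a direct Bernoulli factor. In this paper we
show that these theorems fail for the hyperfinite ${\rm II}_1$ factor, and that
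several much weaker statements fail with them.

There were reasons to expect a positive result. The lower bounds in the standard
computations of $H(\alpha)$ come from abelian subalgebras (see \cite{St2,NS}).
Haagerup and St{\o}rmer, \cite{HS}, proved that the joint entropy of finitely
many finite dimensional algebras is maximal only when it is realized on
commuting subalgebras, while highly non--commutative systems such as the free
shift have entropy zero, \cite{St1}. In the other direction, Golodets and
Neshveyev, \cite{GN}, found automorphisms whose entropy exceeds that of the
restriction to a given invariant Cartan subalgebra. The closest earlier result
is due to Skalski, \cite{Sk}, who showed that the \emph{topological} entropy of
a binary shift can be positive although it vanishes on every invariant abelian
$C^*$--subalgebra. His argument depends on the shift having Connes--St{\o}rmer
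entropy zero, and he left open the corresponding problem for $H(\alpha)$ on the
hyperfinite factor.

We solve this problem by determining every invariant subalgebra of a suitable
automorphism. For each prime $p\ge5$ we construct a mixing automorphism $\alpha$
of the hyperfinite ${\rm II}_1$ factor $M$ with $H(\alpha)=\log p$. Its
invariant von Neumann subalgebras, other than the scalars, correspond to the
non--zero ideals of $\bb F_p[t,t^{-1}]$. All are subfactors of finite index, and
all have entropy $\log p$ (Theorem \ref{thm5.1}). Thus there is no abelian
subsystem, no subsystem of intermediate entropy, and no splitting as a tensor
product. One might hope to recover Sinai's theorem by adjoining an auxiliary
system, since tensor products are known to create commutativity, \cite{NST}.
This is also impossible. If $\sigma$ is a trace preserving automorphism of any
finite von Neumann algebra $Q$, then every abelian subalgebra of $M\vt Q$ which
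is invariant under a power of $\alpha\otimes\sigma$ lies in $1\otimes Q$
(Theorem \ref{thm5.2}). There are similar conclusions for inner automorphisms
and for topological entropy (Corollary \ref{cor5.3} and Theorem \ref{thm5.4}).

Our starting point is a shift on a twisted group algebra, of the kind introduced
by Powers, \cite{Pow}, and generalized by Bures and Yin, \cite{BY}. Narnhofer,
St{\o}rmer and Thirring, \cite{NST}, observed that the tensor square of a binary
shift contains a classical Bernoulli shift. In odd characteristic, the tensor
product of a shift with its opposite contains two of these, which do not commute
with each other, and we pass to the fixed point algebra of a finite group which
interchanges them. This costs a bounded amount of information over a time
interval of any length, so the entropy survives although the Bernoulli shifts do
not. A related effect in finite dimensions is the locking of classical
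correlations, \cite{DHLST}. To find the invariant subalgebras we use weak limits
along powers of $\alpha$, a device familiar from the study of factors in ergodic
theory. Here the limits are products of several widely separated translates of
one element, and their commutation phases allow us to prescribe the Gram matrix
of the Fourier indices.

The second section recalls what we need about entropy and constructs the
automorphism, and the third computes its entropy. Section \ref{sec4} contains
the weak limit arguments, and the main results are deduced in Section
\ref{sec5}.

\section{Preliminaries}\label{sec2}

\indent

In this section we list the properties of entropy which will be used, and then
define the algebras to be studied. Subalgebras always contain the identity, and
a subalgebra $N$ is invariant if $\alpha(N)=N$.

A \emph{tracial system} $(M,\tau,\alpha)$ consists of a von Neumann algebra, a
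faithful normal tracial state, and an automorphism preserving that state. Write
$E_N$ for the trace preserving conditional expectation onto a subalgebra $N$,
and put $\eta(\lambda)=-\lambda\log\lambda$. For finite dimensional subalgebras
$N_1,\ldots,N_k$,
\begin{equation}\label{eq2.1}
H(N_1,\ldots,N_k)=\sup\Big\{\sum_{i_1,\ldots,i_k}\eta(\tau(x_{i_1\ldots i_k}))
-\sum_{j=1}^k\sum_i\tau(\eta(E_{N_j}x^{(j)}_i))\Big\}.
\end{equation}
The supremum is over finite families of positive elements with sum $1$, and
$x^{(j)}_i$ is the sum of those members of the family for which $i_j=i$. Then
$H(\alpha)$ is the supremum of
$\lim_k k^{-1}H(N,\alpha(N),\ldots,\alpha^{k-1}(N))$ over finite dimensional
$N$. It does not increase on restriction to an invariant subalgebra, and
\begin{equation}\label{eq2.2}
H(\alpha^n)\le nH(\alpha)\quad(n\ge1),\qquad
H(\alpha\otimes\sigma)\ge H(\alpha)+H(\sigma)
\end{equation}
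(see \cite{CS,St2}).

Now let $\alpha$ be an automorphism of a unital exact $C^*$--algebra
$\cl A\subseteq B(\cl H)$. For a finite set $\Omega\subseteq\cl A$, let
$rcp(\Omega,\delta)$ be the least $d$ for which there are completely positive
contractions $\cl A\to\bb M_d\to B(\cl H)$ whose composition moves each element
of $\Omega$ by less than $\delta$. The topological entropy is
\begin{equation}\label{eq2.3}
ht(\alpha)=\sup_{\Omega,\delta}\ \limsup_{n\to\infty}\frac1n\log
rcp\Big(\bigcup_{i=0}^{n-1}\alpha^i(\Omega),\delta\Big),
\end{equation}
where it suffices to take $\Omega$ in a dense subalgebra. It does not increase
on restriction to an invariant $C^*$--subalgebra, \cite{Br}. If $\cl A$ is an
invariant weakly dense $C^*$--subalgebra in a tracial system $(M,\tau,\alpha)$,
then
\begin{equation}\label{eq2.4}
H(\alpha)\le ht(\alpha|_{\cl A}).
\end{equation}
Indeed, $H(\alpha)$ is at most the entropy of \cite{CNT} on $M$, this equals the
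corresponding entropy on $\cl A$, \cite[Theorem 3.2.2]{NS}, and the latter is at
most $ht(\alpha|_{\cl A})$, \cite{Dy}. Finally, if $U$ is the canonical unitary
in $\cl A\times_\alpha\bb Z$, then
\begin{equation}\label{eq2.5}
ht(Ad_U)=ht(\alpha),
\end{equation}
by \cite{Br} or \cite[Theorem 5.3]{PS}.

We turn to the construction. Fix a prime $p\ge5$, let $\bb F$ be the field with
$p$ elements, and put $\chi(a)=\exp(2\pi i a/p)$ for $a\in\bb F$. Let
$\cl R=\bb F[t,t^{-1}]$, with the involution $\bar f(t)=f(t^{-1})$, and let
$\cl R_n$ be the span of $1,t,\ldots,t^{n-1}$. Given a sequence
$b(1),b(2),\ldots$ in $\bb F$, put $b(0)=0$ and $b(-n)=-b(n)$, and define a
linear functional $\beta\colon\ \cl R\to\bb F$ by $\beta(t^n)=b(n)$. Then
$\beta(\bar f)=-\beta(f)$, so $(g,f)\mapsto\beta(g\bar f)$ is an alternating
form. Let $K_n$ be the radical of its restriction to $\cl R_n$, and let
$r_n=\dim K_n$. Such nullity sequences were studied for $p=2$ in \cite{PP}. A
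sequence in $\bb F$ is \emph{normal} if every word of length $\ell$ occurs in it
with asymptotic frequency $p^{-\ell}$.

\begin{lemma}\label{lem2.1}
There is a normal sequence $b$ for which $r_n/n\to0$. For each non--zero
$f\in\cl R$, the sequence $(\beta(t^nf))_{n\ge1}$ is then also normal.
\end{lemma}

\begin{proof}
Choose the $b(n)$ independently and uniformly at random, so that $b$ is almost
surely normal. The space $K_n$ depends only on $b(1),\ldots,b(n-1)$. Since the
form is alternating, $r_{n+1}=r_n-1$ if $\beta(t^n\bar f)\ne0$ for some
$f\in K_n$, and $r_{n+1}=r_n+1$ otherwise.

Suppose that $K_n\ne0$. If some $f\in K_n$ has a non--zero constant term, then
$\beta(t^n\bar f)\ne0$ for all but one value of $b(n)$. If not, choose a
non--zero $f\in K_n$ whose lowest exponent is as small as possible. Then
$t^{-1}f\in\cl R_n\setminus K_n$, and since $\beta(t^{i+1}\bar f)=0$ for
$0\le i\le n-2$, we must have $\beta(t^n\bar f)\ne0$ whatever the value of
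$b(n)$. Thus there is $a_n\in\bb F$, determined by $b(1),\ldots,b(n-1)$, such
that $r_{n+1}=r_n-1$ whenever $r_n>0$ and $b(n)\ne a_n$. Put $\xi_n=1$ if
$b(n)=a_n$, and $\xi_n=-1$ otherwise. These variables are independent and
identically distributed with negative mean, and
$r_{n+1}\le\max\{r_n+\xi_n,1\}$. Hence
\begin{equation}\label{eq2.6}
r_n\le 1+\max_{1\le m\le n}(\xi_m+\cdots+\xi_{n-1}),
\end{equation}
and the right side is almost surely $o(n)$ by the strong law of large numbers.

For the last statement, a word of length $\ell$ in $(\beta(t^nf))$ is the image
of a word in $b$ under a fixed linear map. This map is surjective because
$f\ne0$, so its fibres have equal size.
\end{proof}

We fix such a sequence for the rest of the paper. Let $\Lambda=\cl R^2$ and
$\Lambda_n=\cl R_n^2$. For $v=(v',v'')$ and $w=(w',w'')$ in $\Lambda$, define
\begin{equation}\label{eq2.7}
h(v,w)=v'\,\overline{w''}+v''\,\overline{w'}\in\cl R,\qquad
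\omega(v,w)=\beta(h(v,w))\in\bb F.
\end{equation}
Then $h$ is a non--degenerate hermitian form, $\omega$ is alternating, and both
are invariant under multiplication by $t$. Let $G$ be the group of matrices in
$GL_2(\bb F)$ which preserve $h$. It consists of the $2(p-1)$ matrices
\begin{equation}\label{eq2.8}
\left(\begin{matrix}a&0\\0&a^{-1}\end{matrix}\right),\qquad
\left(\begin{matrix}0&a\\a^{-1}&0\end{matrix}\right),\qquad
a\in\bb F\setminus\{0\}.
\end{equation}
We note that $-1\in G$, and that $G$ spans $M_2(\bb F)$ because $p\ge5$.

Define unitaries on $\ell^2(\Lambda)$ by
$u_v\delta_w=\chi(\frac12\omega(v,w))\delta_{v+w}$, where $\frac12$ is computed
in $\bb F$. They satisfy
\begin{equation}\label{eq2.9}
u_vu_w=\chi(\tfrac12\omega(v,w))u_{v+w}=\chi(\omega(v,w))u_wu_v,\qquad
u_v^*=u_{-v}.
\end{equation}
Let $\cl B$ and $P$ be respectively the $C^*$--algebra and the von Neumann
algebra which they generate. The vector $\delta_0$ defines a faithful normal
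trace $\tau$ on $P$, and the $u_v$ form an orthonormal basis of $L^2(P)$. We
write $\hat x(v)=\tau(u_v^*x)$. The formulas
\begin{equation}\label{eq2.10}
\alpha(u_v)=u_{tv},\qquad\theta_g(u_v)=u_{gv},\qquad g\in G,
\end{equation}
define a trace preserving automorphism $\alpha$ and an action $\theta$ of $G$
which commutes with it. Our systems are the restrictions of $\alpha$ to the
fixed point algebras
\begin{equation}\label{eq2.11}
M=P^G,\qquad\cl A=\cl B^G.
\end{equation}
Since $\Lambda$ is an increasing union of finite $G$--invariant subgroups,
$\cl A$ is an AF algebra which is weakly dense in $M$. An element $x\in P$ lies
in $M$ precisely when $\hat x$ is constant on $G$--orbits, so the orbit sums
\begin{equation}\label{eq2.12}
s_w=\sum_{v\in Gw}u_v
\end{equation}
span a dense subspace of $L^2(M)$. For $0\ne f\in\cl R$, let $P_f$ be the von
Neumann algebra generated by $\{u_v:v\in f\Lambda\}$, and let $M_f=P_f^G$. These
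algebras are invariant under $\alpha$, and $M_1=M$. If $v,w$ are not both zero,
then $\tau(u_v^*\alpha^n(u_w))=0$ for large $n$, so $\alpha$ is mixing on $P$
and on all of its invariant subalgebras.

\section{Entropy of fixed point algebras}\label{sec3}

\indent

Here we show that every $M_f$ has entropy $\log p$. The upper bound is a
count of ranks, and the lower bound compares $M_f$ with a Bernoulli shift in
$P_f$. We first identify the algebras.

\begin{lemma}\label{lem3.1}
Each $M_f$ is a hyperfinite ${\rm II}_1$ factor, and
$[M:M_f]=|\Lambda/f\Lambda|<\infty$.
\end{lemma}

\begin{proof}
Given $0\ne v\in f\Lambda$, choose $w\in f\Lambda$ with $h(w,v)\ne0$. By Lemma
\ref{lem2.1}, $\omega(t^nw,v)\ne0$ for some $n$, and then conjugation by
$u_{t^nw}$ multiplies $\hat x(v)$ by a scalar different from $1$. Thus $P_f$ is
a factor, necessarily of type ${\rm II}_1$. Suppose that $g\ne1$, and that
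$z\in P_f$ satisfies $zu_v=u_{gv}z$ for all $v\in f\Lambda$. Then $|\hat z|$ is
invariant under translation by the infinite group $(1-g)f\Lambda$, so $z=0$.
Hence $\theta$ is outer on $P_f$, and $M_f$ is a subfactor of $P_f$ of index
$|G|$, \cite{J}. It is hyperfinite, by the argument given for $\cl A$. Coset
representatives for $f\Lambda$ give an orthonormal basis of $P$ over $P_f$, so
$[P:P_f]=|\Lambda/f\Lambda|$. The formula follows by multiplicativity of the
index.
\end{proof}

\begin{proposition}\label{pro3.2}
The topological entropy of $\alpha$ on $\cl B$ is at most $\log p$.
\end{proposition}

\begin{proof}
Let $\cl B_n$ be the span of $\{u_v:v\in\Lambda_n\}$. The radical of $\omega$ on
the $2n$--dimensional space $\Lambda_n$ is $K_n^2$, so a maximal isotropic
subspace has dimension $n+r_n$. By \eqref{eq2.9}, the corresponding unitaries
span a maximal abelian subalgebra of $\cl B_n$. Thus $\cl B_n$ embeds unitally
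in $\bb M_d$, where $d=p^{n+r_n}$. Extending this embedding to a unital
completely positive map on $\cl B$, and following it by a conditional
expectation onto $\cl B_n$, we obtain $rcp(\Omega,\delta)\le d$ for every finite
set $\Omega\subseteq\cl B_n$.

A finite subset $\Omega$ of the span of the $u_v$ lies in
$\alpha^{-m}(\cl B_{2m})$ for some $m$, and then
$\bigcup_{i<n}\alpha^i(\Omega)\subseteq\alpha^{-m}(\cl B_{n+2m})$. The result
now follows from \eqref{eq2.3}, since $r_n/n\to0$.
\end{proof}

\begin{mythm}\label{thm3.3}
For each non--zero $f\in\cl R$, $H(\alpha|_{M_f})=\log p$.
\end{mythm}

\begin{proof}
The upper bound follows from Proposition \ref{pro3.2} and \eqref{eq2.4}, since
$M_f\subseteq P$. For the lower bound, put $z_i=u_{(t^if,0)}$. The form $h$
vanishes on $\cl R\oplus0$, so the $z_i$ are commuting unitaries of order $p$,
and every non--trivial monomial in them has trace zero. Fix $n$, put $d=p^n$,
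and let $q_1,\ldots,q_d$ be the minimal projections in
$C^*(z_0,\ldots,z_{n-1})$. Let $E=|G|^{-1}\sum_g\theta_g$, and let $N$ be the
algebra of $G$--fixed elements in the span of $\{u_v:v\in f\Lambda_n\}$. This is
a finite dimensional subalgebra of $M_f$ which contains each $E(q_i)$. The
elements
\begin{equation}\label{eq3.1}
x_{i_1\ldots i_k}=E\big(q_{i_1}\alpha^n(q_{i_2})\cdots
\alpha^{(k-1)n}(q_{i_k})\big)\in M_f
\end{equation}
are positive, have sum $1$, and have trace $d^{-k}$. Moreover
$x^{(j)}_i=\alpha^{(j-1)n}(E(q_i))$. Thus \eqref{eq2.1} gives
\begin{equation}\label{eq3.2}
\frac1kH(N,\alpha^n(N),\ldots,\alpha^{(k-1)n}(N))\ge
\log d-\sum_{i=1}^d\tau(\eta(E(q_i))).
\end{equation}
The support projection $e_i$ of $E(q_i)$ is $\bigvee_g\theta_g(q_i)$, so
$\tau(e_i)\le|G|\tau(q_i)$. By concavity of $\eta$,
\begin{equation}\label{eq3.3}
\tau(\eta(E(q_i)))\le\tau(e_i)\,\eta\big(\tau(q_i)/\tau(e_i)\big)
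\le\tau(q_i)\log|G|.
\end{equation}
Combining these estimates with \eqref{eq2.2}, we find that
\begin{equation}\label{eq3.4}
nH(\alpha|_{M_f})\ge H(\alpha^n|_{M_f})\ge n\log p-\log|G|,
\end{equation}
and we may divide by $n$ and let $n\to\infty$.
\end{proof}

\section{Weak limits}\label{sec4}

\indent

Since $b$ is normal, the commutation relations between two widely separated
parts of $P$ can be prescribed at will. We now use this in two ways, first to
decompose the elements of an invariant subalgebra, and then to estimate
commutators.

Let $N$ be a von Neumann subalgebra of $P$. We call a bounded function $m$ on
$\Lambda$ a \emph{multiplier of $N$} if the operator $u_v\mapsto m(v)u_v$ on
$L^2(P)$ maps $L^2(N)$ into itself. The multipliers form a vector space which is
closed under bounded pointwise limits.

\begin{proposition}\label{pro4.1}
Let $N$ be an invariant subalgebra of $P$, let $x\in N$, and put
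$c(v)=|\hat x(v)|^2$. Fix $a_0,a_1,\ldots,a_k\in\Lambda$. For $v_0\in\Lambda$,
define
\begin{equation}\label{eq4.1}
m(v_0)=\sum c(v_1)c(v_2)\cdots c(v_k),
\end{equation}
where the sum is over those $(v_1,\ldots,v_k)\in\Lambda^k$ for which
\begin{equation}\label{eq4.2}
h(v_j,v_i)=h(a_j,a_i),\qquad 0\le i<j\le k.
\end{equation}
Then $m$ is a multiplier of $N$.
\end{proposition}

\begin{proof}
Let $\phi=(\phi_{ij})_{0\le i<j\le k}$ be any family of linear functionals
$\cl R\to\bb F$, and put
\begin{equation}\label{eq4.3}
m_\phi(v_0)=\sum_{v_1,\ldots,v_k\in\Lambda}c(v_1)\cdots c(v_k)
\prod_{0\le i<j\le k}\chi\big(\phi_{ij}(h(v_j,v_i))\big).
\end{equation}
We first show that $m_\phi$ is a multiplier of $N$. For each $\ell\ge1$, choose
integers $0=n_0<n_1<\cdots<n_k$ with $n_j-n_{j-1}>2\ell$ and
\begin{equation}\label{eq4.4}
b(n_j-n_i+s)=\phi_{ij}(t^s),\qquad|s|\le\ell,\quad 0\le i<j\le k.
\end{equation}
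They can be chosen successively. Once $n_0,\ldots,n_{j-1}$ are fixed, the
conditions on $n_j$ prescribe $b$ on $j$ disjoint intervals in given relative
positions, and by normality they hold for infinitely many $n_j$. For $y\in P$,
put
\begin{equation}\label{eq4.5}
y_\ell=\alpha^{n_k}(x)\cdots\alpha^{n_1}(x)\;y\;
\big(\alpha^{n_1}(x)\cdots\alpha^{n_k}(x)\big)^*.
\end{equation}
We claim that, for arbitrary $x,y\in P$,
\begin{equation}\label{eq4.6}
\lim_{\ell\to\infty}\hat y_\ell(z)=m_\phi(z)\hat y(z),\qquad z\in\Lambda.
\end{equation}

Suppose first that $\hat x$ and $\hat y$ have finite support. A typical term in
the expansion of \eqref{eq4.5} is a multiple of
\begin{equation}\label{eq4.7}
u_{t^{n_k}v_k}\cdots u_{t^{n_1}v_1}\,u_{v_0}\,
\big(u_{t^{n_1}w_1}\cdots u_{t^{n_k}w_k}\big)^*.
\end{equation}
For large $\ell$, this contributes to $\hat y_\ell(z)$ only if $v_0=z$ and
$w_j=v_j$ for all $j$. In that case we reverse the order of the first $k+1$
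factors, using \eqref{eq2.9}, and find that \eqref{eq4.7} equals
\begin{equation}\label{eq4.8}
\prod_{0\le i<j\le k}\chi\big(\beta(t^{n_j-n_i}h(v_j,v_i))\big)\,u_{v_0}.
\end{equation}
By \eqref{eq4.4}, this phase is the one in \eqref{eq4.3} when $\ell$ is large,
which proves \eqref{eq4.6} for such $x$ and $y$. On norm bounded sets, both
$\hat y_\ell(z)$ and $m_\phi(z)\hat y(z)$ are $\|\cdot\|_2$--continuous
functions of $(x,y)$, uniformly in $\ell$. The claim therefore follows from the
Kaplansky density theorem.

If $x,y\in N$, then $(y_\ell)$ is a bounded sequence in $N$, so its weak limit
lies in $L^2(N)$. Thus $m_\phi$ is a multiplier of $N$. The families $\phi$ form
a compact abelian group, and by orthogonality of characters
\begin{equation}\label{eq4.9}
m(v_0)=\int m_\phi(v_0)\prod_{i<j}\chi\big(-\phi_{ij}(h(a_j,a_i))\big)\,d\phi,
\end{equation}
where $d\phi$ is normalized Haar measure. Hence $m$ is also a multiplier.
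\end{proof}

To interpret \eqref{eq4.2}, we extend $h$ to $\bb K^2$, where $\bb K=\bb F(t)$,
and let $\cl U$ be the group of elements of $GL_2(\bb K)$ which preserve it.

\begin{lemma}\label{lem4.2}
\begin{itemize}
\item[(i)] Suppose that $a_0,\ldots,a_k\in\bb K^2$, and that three disjoint
pairs of indices from $\{1,\ldots,k\}$ give bases of $\bb K^2$. If
$v_0,\ldots,v_k$ satisfy \eqref{eq4.2}, then there is a unique $\kappa\in\cl U$
such that $v_i=\kappa a_i$ for $0\le i\le k$.
\item[(ii)] The only finite subgroup of $\cl U$ which contains $G$ is $G$
itself.
\end{itemize}
\end{lemma}

\begin{proof}
Since $h$ is hermitian, \eqref{eq4.2} holds for all $i\ne j$. For $s=1,2,3$, let
$\kappa_s$ be the linear map which takes $a_i$ to $v_i$ for the two indices in
the $s$th pair. Then $h(\kappa_sv,\kappa_{s'}w)=h(v,w)$ for all $v,w$ whenever
$s\ne s'$. By non--degeneracy, each $\kappa_s$ is invertible, and this identity
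determines $\kappa_s$ from $\kappa_{s'}$. Thus any two of the maps agree, being
determined by the third, and their common value $\kappa$ lies in $\cl U$. Given
$i$, choose one of the pairs which does not contain it. Then
$h(v_i,\kappa a_j)=h(\kappa a_i,\kappa a_j)$ for both indices $j$ in this pair,
so $v_i=\kappa a_i$. Uniqueness is clear.

For the second part, let $\kappa$ belong to such a subgroup. For each $g\in G$,
the matrix $\kappa g$ has finite order, so its trace is an element of $\bb F(t)$
which is algebraic over $\bb F$, and hence lies in $\bb F$. As $G$ spans
$M_2(\bb F)$, all entries of $\kappa$ lie in $\bb F$, and so $\kappa\in G$.
\end{proof}

\begin{proposition}\label{pro4.3}
Let $N$ be an invariant subalgebra of $M$. If $y\in N$ and $\hat y(w)\ne0$, then
$s_w\in N$.
\end{proposition}

\begin{proof}
We may assume that $N\ne\bb C1$. Choose a non--zero $x\in N$ with $\tau(x)=0$,
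scaled so that $c=|\hat x|^2$ has maximum value $1$, and extend $c$ by zero to
$\bb K^2$. The set $S=\{v:c(v)=1\}$ is finite and $G$--invariant, and it does
not contain $0$. It therefore spans $\bb K^2$, since $G$ spans $M_2(\bb F)$. Put
\begin{equation}\label{eq4.10}
\psi(\kappa)=\prod_{a\in S}c(\kappa a),\qquad\kappa\in\cl U.
\end{equation}
An element of $\cl U$ is determined by its restriction to $S$, so
$\sum_\kappa\psi(\kappa)\le\|c\|_1^{|S|}<\infty$. We have $0\le\psi\le1$, and
$\psi(\kappa)=1$ precisely when $\kappa S=S$. The elements with this property
form a finite group containing $G$, which equals $G$ by Lemma \ref{lem4.2} (ii).

Now apply Proposition \ref{pro4.1} with $a_0=w$, taking for $a_1,\ldots,a_k$ a
list in which each element of $S$ appears $r\ge3$ times. By Lemma \ref{lem4.2}
(i), the resulting multiplier is
\begin{equation}\label{eq4.11}
m_r(v)=\sum_{\kappa\in\cl U,\ \kappa w=v}\psi(\kappa)^r.
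\end{equation}
As $r\to\infty$, these functions converge uniformly to $|\{g\in G:gw=v\}|$,
which is a positive multiple of the characteristic function of $Gw$. That
characteristic function is therefore a multiplier of $N$. Applying it to $y$
gives $\hat y(w)s_w\in L^2(N)\cap P=N$.
\end{proof}

We now consider commutators. Let $(Q,\tau,\sigma)$ be any tracial system, and
form the von Neumann algebra crossed products
\begin{equation}\label{eq4.12}
L=(M\vt Q)\times_{\alpha\otimes\sigma}\bb Z,\qquad
L_0=Q\times_\sigma\bb Z\subseteq L.
\end{equation}
Let $U$ be the canonical unitary and let $\gamma=Ad_U$. We say that a bounded
sequence has \emph{mean} $\mu$ if its averages over intervals $I\subseteq\bb N$
converge to $\mu$ as $|I|\to\infty$, uniformly in the position of $I$. The
sequences which have a mean form a uniformly closed space containing the null
sequences. By the mean ergodic theorem, this space contains each sequence of the
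form $(\tau(a\gamma^{kn}(a')))_{n\ge1}$.

\begin{proposition}\label{pro4.4}
If $x\in L$ is self--adjoint and $x\notin L_0$, then for every $k\ge1$,
\begin{equation}\label{eq4.13}
\limsup_{n\to\infty}\|[x,\gamma^{kn}(x)]\|_2>0.
\end{equation}
\end{proposition}

\begin{proof}
We regard $L$ as a subalgebra of $\widetilde L=(P\vt Q)\times\bb Z$, and write
$E_0$ for the conditional expectation of $\widetilde L$ onto $L_0$. The space
$L^2(\widetilde L)$ is the orthogonal sum of the subspaces $u_vL^2(L_0)$, and
the corresponding components of $z\in\widetilde L$ are $u_vE_0(u_v^*z)$. For
$z\in L$ and non--zero $v,w\in\Lambda$, put
\begin{align}
c_n^z(v,w)&=E_0\big((u_vu_{t^nw})^*z\gamma^n(z)\big),\label{eq4.14}\\
d_n^z(v,w)&=E_0\big((u_{t^nw}u_v)^*\gamma^n(z)z\big).\label{eq4.15}
\end{align}
Call $z\in L$ \emph{finite} if it is a finite sum $\sum u_vz_{v,j}U^j$ with
$z_{v,j}\in Q$. Such elements form a weakly dense $*$--subalgebra of $L$, and
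they satisfy $z_{gv,j}=z_{v,j}$ for $g\in G$. Writing $z_v=\sum_jz_{v,j}U^j$ and
multiplying out, we obtain, for fixed $v,w$ and all large $n$,
\begin{equation}\label{eq4.16}
c_n^z(v,w)=\sum_jz_{v,j}U^j\gamma^n(z_{t^{-j}w}),\qquad
d_n^z(v,w)=\sum_j\sigma^n(z_{w,j})U^jz_{t^{-j}v}.
\end{equation}
These expressions do not involve $z_0=E_0(z)$, and they are unchanged when $v$
is replaced by $gv$. By the trace property, the square of the $2$--norm of the
first is a finite sum of terms $\tau(a\gamma^n(a'))$. On norm bounded sets,
\eqref{eq4.14} and \eqref{eq4.15} are $\|\cdot\|_2$--continuous in $z$,
uniformly in $n$. The Kaplansky density theorem thus gives the following facts
about our element $x$, where $y=x-E_0(x)\ne0$.
\begin{itemize}
\item[(a)] For $g\in G$, the differences $c_n^x(gv,w)-c_n^x(v,w)$ and
$d_n^x(gv,w)-d_n^x(v,w)$ tend to $0$ in $2$--norm.
\item[(b)] The difference $c_n^x(v,w)-c_n^y(v,w)$ tends to $0$ in $2$--norm.
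\item[(c)] The sequence $\|c^x_{kn}(v,w)\|_2^2$ has a mean $\mu(v,w)$.
\end{itemize}

We next show that some $\mu(v,w)$ is positive. Since $y$ is self--adjoint,
$\|y\gamma^{kn}(y)\|_2^2=\tau(y^2\gamma^{kn}(y^2))$. The mean of this sequence
is the squared norm of the projection of $y^2$ onto the $\gamma^k$--invariant
vectors, and so is at least $\tau(y^2)^2$. Fix $0<\vp<\tau(y^2)$, and choose a
finite element $z$ with $E_0(z)=0$ such that
$\|y\gamma^n(y)-z\gamma^n(z)\|_2\le\vp$ for all $n$. There is a finite set
$F\subseteq\Lambda\setminus\{0\}$ such that, for every $n$, $z\gamma^n(z)$ lies
in the sum of the spaces $u_{v+t^nw}L^2(L_0)$ with $v,w\in F$. Consequently
\begin{equation}\label{eq4.17}
\|y\gamma^n(y)\|_2^2\le\vp^2+\sum_{v,w\in F}\|c_n^y(v,w)\|_2^2,
\end{equation}
and (b) and (c) show that $\mu(v,w)>0$ for some $v,w\in F$. By (a), we may
replace $v$ by any $gv$. The orbit $Gv$ spans $\bb K^2$, so we may assume that
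$h(w,v)\ne0$.

Now $\omega(v,t^nw)=-\beta(t^nh(w,v))$, so by Lemma \ref{lem2.1} this equals $1$
on arbitrarily long intervals of positive integers. It follows from (c) that
there are arbitrarily large multiples $n$ of $k$ for which
\begin{equation}\label{eq4.18}
\omega(v,t^nw)=1,\qquad\|c_n^x(v,w)\|_2^2\ge\mu(v,w)/2.
\end{equation}
For these $n$, consider the components of $[x,\gamma^n(x)]$ at $v+t^nw$ and at
$-v+t^nw$. By \eqref{eq2.9}, their $2$--norms are
\begin{equation}\label{eq4.19}
\|\chi(1)c_n^x(v,w)-d_n^x(v,w)\|_2\quad\text{and}\quad
\|\chi(-1)c_n^x(-v,w)-d_n^x(-v,w)\|_2.
\end{equation}
Applying (a) with $g=-1$, we conclude that
\begin{equation}\label{eq4.20}
|\chi(1)-\chi(-1)|\,\|c_n^x(v,w)\|_2\le2\|[x,\gamma^n(x)]\|_2+o(1).
\end{equation}
Since $p$ is odd, $\chi(1)\ne\chi(-1)$, and \eqref{eq4.13} follows from
\eqref{eq4.18}.
\end{proof}

In $M$ itself there is a uniform estimate. For the free shift, which has entropy
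zero, the limit below equals $2\|x-\tau(x)1\|_2^4$.

\begin{proposition}\label{pro4.5}
For every $x\in M$,
\begin{equation}\label{eq4.21}
\lim_{n\to\infty}\frac1n\sum_{j=1}^n\|[x,\alpha^j(x)]\|_2^2
\ge\|x-\tau(x)1\|_2^4.
\end{equation}
\end{proposition}

\begin{proof}
Put $c=|\hat x|^2$. If $c$ has finite support and $j$ is large, then
\begin{equation}\label{eq4.22}
\|[x,\alpha^j(x)]\|_2^2=\sum_{v,w}c(v)c(w)\,
\big|1-\chi\big(\beta(t^jh(w,v))\big)\big|^2.
\end{equation}
By Lemma \ref{lem2.1}, the limit in \eqref{eq4.21} is then
$2\sum c(v)c(w)$, summed over the pairs with $h(w,v)\ne0$. This formula extends
to all $x\in M$ by approximation. As $c$ is $G$--invariant, it remains to show
that $h(gw,v)\ne0$ for at least half of the elements $g\in G$, whenever
$v,w\ne0$. For the two families in \eqref{eq2.8}, $h(gw,v)$ is respectively
\begin{equation}\label{eq4.23}
a\,w'\overline{v''}+a^{-1}w''\overline{v'}\qquad\text{and}\qquad
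a\,w''\overline{v''}+a^{-1}w'\overline{v'}.
\end{equation}
If both coefficients in one expression are zero, then $v$ and $w$ lie on
coordinate axes and the other expression never vanishes. Otherwise each
expression vanishes for at most two values of $a$, and $4\le p-1=|G|/2$.
\end{proof}

\section{Main results}\label{sec5}

\indent

We can now describe all subsystems of $(M,\tau,\alpha)$.

\begin{mythm}\label{thm5.1}
For each prime $p\ge5$, the automorphism $\alpha$ of the hyperfinite
${\rm II}_1$ factor $M$ is mixing and has entropy $\log p$. Its invariant von
Neumann subalgebras are precisely $\bb C1$ and the algebras $M_f$,
$0\ne f\in\cl R$. In particular, every invariant subalgebra $N\ne\bb C1$ is a
subfactor of finite index, and $H(\alpha|_N)=\log p$.
\end{mythm}

\begin{proof}
In view of Lemma \ref{lem3.1} and Theorem \ref{thm3.3}, we need only show that
an invariant subalgebra $N\ne\bb C1$ is one of the $M_f$. Let
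$\Sigma=\{w\in\Lambda:s_w\in N\}$. By Proposition \ref{pro4.3}, $L^2(N)$ is the
closed span of $\{s_w:w\in\Sigma\}$. Thus $\Sigma\ne\{0\}$, and $\Sigma$ is
invariant under $G$ and under $t^{\pm1}$. We will prove that it is closed under
addition.

If $v,w\in\Sigma$, then $s_vs_w\in N$, and its coefficient at $v+w$ is
\begin{equation}\label{eq5.1}
\sum\chi(\tfrac12\omega(\tilde v,\tilde w)),\qquad
\tilde v\in Gv,\quad\tilde w\in Gw,\quad\tilde v+\tilde w=v+w.
\end{equation}
By Proposition \ref{pro4.3}, $v+w\in\Sigma$ whenever this sum is non--zero. Say
that $v$ lies \emph{below} $w$ if every exponent of $t$ occurring in $v$ is less
than every exponent occurring in $w$. The action of $G$ does not change the set
of exponents in a vector, so in this case \eqref{eq5.1} has a single term and
$v+w\in\Sigma$.

Being $G$--invariant, $\Sigma$ contains a basis $a_1,a_2$ of $\bb K^2$. For
large $n$, the vector $z=a_1+t^na_2$ lies in $\Sigma$. An element of $G$ which
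fixes $z$ must fix both $a_1$ and $a_2$, so $z$ has trivial stabilizer.

Now let $v,w\in\Sigma$ be arbitrary, and put $y=v+w$. After multiplying $z$ by a
power of $t$, we may assume that $v$ and $w$ lie below $z$, so that
$v+z\in\Sigma$. If $g(v+z)+\tilde w=y+z$ with $g\in G$ and $\tilde w\in Gw$,
then comparison of the high exponents gives $gz=z$, whence $g=1$ and
$\tilde w=w$. The sum \eqref{eq5.1} for the pair $v+z$, $w$ therefore has a
single term, and $y+z\in\Sigma$. Finally, consider the pair $y+z$, $-z$, noting
that $-z\in Gz\subseteq\Sigma$. If $g(y+z)-g'z=y$, then $gz=g'z$ and so $g=g'$.
Since $\omega$ is $G$--invariant, every term of \eqref{eq5.1} for this pair
equals $\chi(\frac12\omega(y+z,-z))$. The sum is thus non--zero, and
$y\in\Sigma$.

We have shown that $\Sigma$ is an additive subgroup of $\Lambda$. It is
invariant under $G$ and $t^{\pm1}$, and hence under $M_2(\cl R)$. Thus
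$\Sigma=I\oplus I$ for a non--zero ideal $I$ of $\cl R$. As $\cl R$ is a
principal ideal domain, $\Sigma=f\Lambda$ for some $f\ne0$. Then
$L^2(N)=L^2(M_f)$, so $N=M_f$.
\end{proof}

This answers the question in \cite{Sk}, and shows that neither Sinai's theorem
nor the existence of factors of intermediate entropy extends to
$(M,\tau,\alpha)$. The system also admits no decomposition as a tensor product
of two non--trivial systems, since a subfactor of finite index has a finite
dimensional relative commutant, \cite{J}. Thus the weak Pinsker property fails
as well.

The next result shows that an auxiliary system is of no help. An automorphism
$\gamma$ is \emph{asymptotically abelian} on an invariant subalgebra $D$ if
$\|[x,\gamma^n(y)]\|_2\to0$ for all $x,y\in D$. This includes abelian algebras
and the non--commutative Bernoulli shifts of \cite{CS}.

\begin{mythm}\label{thm5.2}
Let $(Q,\tau,\sigma)$ be any tracial system and let $k\ge1$.
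\begin{itemize}
\item[(i)] If $D\subseteq M\vt Q$ is invariant under $(\alpha\otimes\sigma)^k$,
and this automorphism is asymptotically abelian on $D$, then
$D\subseteq1\otimes Q$.
\item[(ii)] If $D\subseteq(M\vt Q)\times_{\alpha\otimes\sigma}\bb Z$ is
invariant under $Ad_{U^k}$, and this automorphism is asymptotically abelian on
$D$, then $D\subseteq Q\times_\sigma\bb Z$.
\end{itemize}
\end{mythm}

\begin{proof}
In (ii), Proposition \ref{pro4.4} shows that each self--adjoint element of $D$
lies in $L_0=Q\times_\sigma\bb Z$. Part (i) is a special case, since
$(M\vt Q)\cap L_0=1\otimes Q$.
\end{proof}

\begin{mycor}\label{cor5.3}
\begin{itemize}
\item[(i)] For each prime $p\ge5$, the hyperfinite ${\rm II}_1$ factor has an
inner automorphism of entropy $\log p$ which acts as the identity on every
invariant abelian subalgebra.
\item[(ii)] The hyperfinite ${\rm II}_1$ factor has a mixing automorphism of
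infinite entropy such that no non--zero power leaves invariant an abelian
subalgebra other than $\bb C1$.
\end{itemize}
\end{mycor}

\begin{proof}
For (i), take $Ad_U$ on $L=M\times_\alpha\bb Z$. By Theorem \ref{thm5.2} (ii)
with $Q=\bb C$, every invariant abelian subalgebra lies in $\{U\}''$, where
$Ad_U$ is the identity. This applies in particular to the center. An element of
$\{U\}''$ which commutes with $s_w$, for some $w\ne0$, is a scalar because
$\alpha^j(s_w)\ne s_w$ for $j\ne0$. Thus $L$ is a ${\rm II}_1$ factor. It is
injective, and so is hyperfinite, \cite{Co}. By \eqref{eq2.4}, \eqref{eq2.5},
Proposition \ref{pro3.2} and Theorem \ref{thm3.3},
\begin{equation}\label{eq5.2}
\log p=H(\alpha|_M)\le H(Ad_U)\le ht(Ad_U|_{\cl A\times_\alpha\bb Z})
=ht(\alpha|_{\cl A})\le\log p.
\end{equation}

For (ii), take the tensor product of countably many copies of $(M,\tau,\alpha)$.
It is mixing, and its entropy is infinite by \eqref{eq2.2}. Let $D$ be an
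abelian subalgebra which is invariant under a non--zero power. For each $j$,
Theorem \ref{thm5.2} (i) shows that $D$ lies in the tensor product of all the
copies except the $j$th. The intersection of these algebras is $\bb C1$.
\end{proof}

We end with topological entropy. Lindenstrauss, \cite{L}, proved that a
homeomorphism of a finite dimensional compact metric space has factors of every
smaller entropy. This fails for AF algebras, although they are the
non--commutative counterparts of zero dimensional spaces.

\begin{mythm}\label{thm5.4}
Let $\cl C\ne\bb C1$ be an invariant unital $C^*$--subalgebra of the AF algebra
$\cl A$. Then $\cl C$ is not abelian, and $ht(\alpha|_{\cl C})=\log p$.
\end{mythm}

\begin{proof}
By Theorem \ref{thm5.1}, the weak closure of $\cl C$ is one of the factors
$M_f$, so $\cl C$ is not abelian. It is exact, being a subalgebra of an AF
algebra. By Theorem \ref{thm3.3}, \eqref{eq2.4} and Proposition \ref{pro3.2},
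\begin{equation}\label{eq5.3}
\log p=H(\alpha|_{M_f})\le ht(\alpha|_{\cl C})\le ht(\alpha|_{\cl B})\le\log p,
\end{equation}
and equality holds throughout.
\end{proof}

\begin{myrem}\label{rem5.5}
The algebra $P$ contains $M$ with index $2(p-1)$, and it does contain a
classical Bernoulli shift of full entropy, generated by the unitaries
$u_{(t^i,0)}$. The conclusion of Sinai's theorem is therefore not inherited by
subfactors of finite index. Three questions are left open by our methods. We do
not know whether every ergodic tracial system of positive entropy has an
extension of finite index containing a Bernoulli shift, whether Sinai's theorem
holds for all asymptotically abelian systems, or whether an automorphism of
positive entropy can have no non--trivial proper invariant subalgebra at all.
$\hfill\square$
\end{myrem}

\end{document}
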